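\documentclass[12pt]{article}

\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\eps{\varepsilon}
\def\LL{\mathcal{L}}
\DeclareMathOperator{\per}{per}
\newcommand\ip[2]{\langle #1 , #2 \rangle}
\newcommand\step[1]{\vspace{2mm}\noindent{\bf Step #1}}

\begin{document}

\title{The concentration function of the permanent \\ of a random sign matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the permanent of an $n \times n$ matrix of independent random signs
lies in a given interval of length $\eps \sqrt{n!}$ with probability at most
$C(n^C \eps^c + e^{-cn})$. With high probability its modulus is therefore
$\sqrt{n!}$ up to a polynomial factor. This is the analogue for signs of the
permanent anti-concentration conjecture of Aaronson and Arkhipov. The bound extends
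to a wide class of entries, with arbitrary means.

\vskip 0.5\baselineskip

\noindent {\bf Sur la fonction de concentration du permanent.} Le permanent d'une
matrice $n \times n$ de signes al\'eatoires ind\'ependants appartient \`a un
intervalle donn\'e de longueur $\eps\sqrt{n!}$ avec probabilit\'e au plus
$C(n^C \eps^c + e^{-cn})$. Avec grande probabilit\'e, son module vaut donc
$\sqrt{n!}$ \`a un facteur polynomial pr\`es.
\end{abstract}

\section{Introduction}

\noindent For a real random variable $S$ and $\eps \geq 0$, {\em L\'evy's
concentration function} is
\[ \LL(S; \eps) = \sup_{x \in \RR} \PP \{ |S - x| \leq \eps \}~. \]
When $S$ is a weighted sum of independent variables, it is governed by the length
and the arithmetic of the vector of weights; see Hal\'asz \cite{H}, Rudelson and
Vershynin \cite{RV}, and Friedland and Sodin \cite{FS}. The bounds of \cite{RV} were
designed to show that a random matrix is far from singular. In that application the
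weights are proportional to the cofactors of a row. They form a vector orthogonal to
all the other rows, and this is how its Diophantine properties are established.

The permanent
\[ \per A = \sum_{\pi \in S_n} \prod_{i=1}^n A_{i \pi(i)} \]
is also a weighted sum of the entries of a row, but its cofactors satisfy no such
equations. If the entries are independent, centred and of variance one, then
$\EE (\per A)^2 = n!$, and one expects $\sqrt{n!}$ to be the typical size.

For complex Gaussian entries, Aaronson and Arkhipov \cite{AA} conjectured that
\begin{equation}\label{pacc}
\PP \left\{ |\per A| < \sqrt{n!} \, / \, P(n, 1/\delta) \right\} \leq \delta
\end{equation}
for some polynomial $P$. Koehler and Leung \cite{KL} recently proved this by means of
an exact Gaussian integration. Does (\ref{pacc}) survive when the entries have atoms?

For random signs, Tao and Vu \cite{TV} showed that
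$|\per A| \geq n^{-o(n)} \sqrt{n!}$ with high probability, and Chen \cite{C} improved
the factor $n^{-o(n)}$ to $e^{-Cn}$. Hunter, Kwan and Sauermann \cite{HKS} proved that
$\LL(\per A; 0) \leq e^{-cn}$. These are the strongest results for signs that we know
of. The following theorem implies them, and replaces the exponential loss by a
polynomial one.

\begin{theorem}\label{thm1}
Let $A$ be an $n \times n$ matrix with independent entries, uniformly distributed
in $\{-1, 1\}$. Then, for every $\eps \geq 0$,
\begin{equation}\label{main}
\LL \left( \per A; \, \eps \sqrt{n!} \right)
   \leq C \left\{ n^C \eps^c + e^{-cn} \right\}~,
\end{equation}
where $C, c > 0$ are absolute constants.
\end{theorem}

In particular (\ref{pacc}) holds for signs whenever $\delta \geq 2C e^{-cn}$. Together
with Chebyshev's inequality, this gives $\log |\per A| = \frac12 \log n! + O(\log n)$
with probability tending to one.

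The proof uses only an upper bound on the characteristic functions of the entries.

\begin{theorem}\label{thm2}
Let $h \geq 1$, and let $A$ be an $n \times n$ matrix with independent real entries
such that
\begin{equation}\label{hyp}
\left| \EE \exp (i u A_{jk}) \right| \leq \exp \left\{ - \frac{1 - \cos hu}{h^2} \right\}
\quad \text{for all } u \in \RR \text{ and all } j, k~.
\end{equation}
Then (\ref{main}) holds, with $C, c > 0$ depending only on $h$.
\end{theorem}

Since $|\cos u| \leq \exp(-\frac12 \sin^2 u)$, signs satisfy (\ref{hyp}) with $h = 2$.
Thus it suffices to prove Theorem~\ref{thm2}. Its hypothesis also holds for every
lattice or absolutely continuous law with variance one and finite fourth moment
(Remark~1). From now on, $C$ and $c$ are positive constants that depend at most on $h$
and may change from line to line.

We eliminate the rows one at a time. As in \cite{KL}, the entries of a row are merged,
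two at a time, into one entry whose size is the Euclidean norm of the row. In place of
the Gaussian integration we use two correlation inequalities, obtained by Ginibre's
duplication method \cite{G}. The merged entry has to remain an integer, and the rounding
must cost only a factor $1 + O(1/n)$ per row; we achieve this with splines. The
elimination stops when about $\log(1/\eps)$ rows are left. At that point a bound with
exponential loss suffices, and we prove one in Section~\ref{crude} by a Euclidean
version of the induction in \cite{HKS}.

\section{Proof of Theorem~\ref{thm2}}

Say that a random variable has {\em rate $\rho$} if it is the sum of a
Poisson($\rho$) number of independent random signs. Its characteristic function is then
$\exp\{-\rho(1 - \cos u)\}$. Put $\lambda = h^{-2} \leq 1$, and let $Y_n$ be an
$n \times n$ matrix with independent entries of rate $\lambda$. The bound with
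exponential loss reads as follows.

\begin{proposition}\label{prop}
For all $n \geq 1$ and $\eps > 0$,
\[ \PP \left\{ |\per Y_n| \leq \eps \sqrt{n!} \right\}
   \leq C^n \sqrt{\eps} + C e^{-cn}~. \]
\end{proposition}

\step{1} (this follows the first two steps of \cite{FS}): Let $g$ be a standard
Gaussian variable, and set
\[ f_n(t) = \EE \exp (i t \per Y_n)~, \qquad
   Q_n(T) = \EE f_n(Tg) = \EE \exp \left\{ - T^2 (\per Y_n)^2 / 2 \right\}~. \]
Given the other rows, $\per A$ is a linear form in any one row. By (\ref{hyp}), the
modulus of its characteristic function can only increase when this row is replaced by
$h$ times an independent row of $Y_n$. After $n$ replacements we obtain
$|\EE \exp(it \per A)| \leq f_n(h^n t)$. The indicator of $|y - x| \leq r$ is at most
$2 \exp\{-(y-x)^2/2r^2\} = 2 \EE \exp\{ig(y-x)/r\}$, so
\begin{equation}\label{smooth}
\LL(\per A; r) \leq 2 \, Q_n(h^n / r)~.
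\end{equation}

\step{2:} Fix $n \geq 2$ and $t \in \RR$. For $x \in \ZZ^n$, let $Y(x)$ be the matrix
$Y_n$ with its first row replaced by $x$, and let
\[ \Psi_t(x) = \EE \exp \{ i t \per Y(x) \}~. \]
By the symmetries of $Y_n$, the function $\Psi_t$ is real and invariant under
permutations and sign changes of the coordinates. Also
$\Psi_t(k, 0, \dots, 0) = f_{n-1}(kt)$.

Let $y, z \in \ZZ^{n-1}$ be the first two columns of $Y(x)$ without their top entries.
Fix $x_3, \dots, x_n$ and condition on the remaining columns. Expansion along the first
two columns gives
\[ t \per Y(x) = x_1 \ip{w}{z} + x_2 \ip{w}{y} + \ip{y}{Mz}~, \]
where the vector $w$ and the {\em symmetric} matrix $M$ do not depend on
$x_1, x_2, y, z$. Denote
\[ \Theta(k, l) = \EE_{y,z} \exp \big\{ i \big( k \ip{w}{z} + l \ip{w}{y}
     + \ip{y}{Mz} \big) \big\}~, \qquad \phi(k) = \frac{\Theta(k, 0)}{\Theta(0,0)}~. \]
The characteristic functions of $y$ and $z$ are positive. Integrating first in $z$ we see
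that $\Theta(k,0) > 0$, and integrating first in $y$ we see that
$\Theta(k,0) \leq \Theta(0,0)$. Moreover $\Theta(0,k) = \Theta(k,0) = \Theta(-k,0)$.
Thus $\phi$ is even, $0 < \phi \leq 1$ and $\phi(0) = 1$. We claim that
\begin{equation}\label{corr}
|\Theta(k,l)| \leq \Theta(0,0) \, \phi(k) \phi(l)~, \qquad
\phi(k)^2 \phi(l)^2 \leq \phi(k+l) \phi(k-l)~.
\end{equation}
(For Gaussian measures on lattices, the second inequality is due to Regev and
Stephens-Davidowitz \cite{RS}.)

Two independent variables $\xi, \xi'$ of rate $\lambda$ can be generated as follows.
Take a Poisson($2\lambda$) number of signs $\sigma_j$, and assign each to $\xi$ or to
$\xi'$ according to a further independent sign $\sigma_j'$. Then
$\xi + \xi' = \sum \sigma_j$ and $\xi - \xi' = \sum \sigma_j \sigma_j'$. Given the number
of signs, these two sums are independent, symmetric and identically distributed.

Apply this in every coordinate to $(y,z)$ and an independent copy $(y',z')$. Let
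$\mathcal F$ be generated by all the Poisson numbers, and put $y_\pm = y \pm y'$,
$z_\pm = z \pm z'$. Given $\mathcal F$, these four vectors are independent and
symmetric, and $(y_+, z_+)$ has the same law as $(y_-, z_-)$. Let
\[ \Xi(k,l) = \EE \Big[ \exp \Big\{ \frac{i}{2} \big( k \ip{w}{z_+} + l \ip{w}{y_+}
     + \ip{y_+}{Mz_+} \big) \Big\} \, \Big| \, \mathcal F \Big]~. \]
We have $2\ip{y}{Mz} + 2\ip{y'}{Mz'} = \ip{y_+}{Mz_+} + \ip{y_-}{Mz_-}$ and
$2kz + 2k'z' = (k+k') z_+ + (k-k') z_-$, and similarly for $y$. Hence
\begin{equation}\label{dup}
\Theta(k,l) \, \Theta(k',l') = \EE \big[ \Xi(k+k', l+l') \, \Xi(k-k', l-l') \big]~.
\end{equation}
Changing the sign of $z_+$ shows that $\Xi(k,-l) = \overline{\Xi(k,l)}$. Therefore
\[ \Theta(k,l) \Theta(0,0) = \EE \, \Xi(k,l)^2~, \qquad
   \Theta(k,0) \Theta(0,l) = \EE \, |\Xi(k,l)|^2~, \]
which proves the first inequality in (\ref{corr}). For the second, note that $\Xi(k,0)$
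is real, and apply the Cauchy--Schwarz inequality to
$\Theta(k,0)\Theta(l,0) = \EE [\Xi(k+l,0) \, \Xi(k-l,0)]$.

\step{3:} We derive three inequalities in which the factor $\phi(1)$ is traded for a
change of the argument of $\phi$. Write $\phi(1) = e^{-\alpha}$. By (\ref{corr}) with
$l = 1$, the even function
\[ G(k) = \log \phi(k) + \alpha k^2 \]
is convex on $\ZZ$, and hence non-decreasing for $k \geq 0$. In particular
$\phi(k+1) \geq \phi(k) \phi(1)^{2k+1}$. By the inequality of arithmetic and geometric
means,
\begin{equation}\label{moveA}
\phi(1) \phi(k) \leq \frac{2k}{2k+1} \, \phi(k) + \frac{1}{2k+1} \, \phi(k+1)~,
\qquad k \geq 1~.
\end{equation}

This inequality alone is too wasteful (Remark~3), so we also interpolate $\phi$. Let $B_j$
be the density of the sum of $j$ independent variables uniform on $[-\frac12, \frac12]$.
Put $J = 100$ and $B = B_J$. The function $B$ is even, log-concave, at most $1$, and
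positive exactly on $(-J/2, J/2)$. Its Fourier transform vanishes to order $J$ on
$2\pi\ZZ \setminus \{0\}$. By Poisson summation,
\begin{equation}\label{repr}
\sum_{k \in \ZZ} B(k-r) P(k) = \int B(x-r) P(x) \, dx
\end{equation}
for every $r \in \RR$ and every polynomial $P$ of degree less than $J$. Thus
$k \mapsto B(k-r)$ is a probability distribution on $\ZZ$ with mean $r$ and variance
$J/12$. Define
\[ u(r) = \sum_{k \in \ZZ} B(k-r) \phi(k)~. \]

Let $q = 12/J$. The distribution $\omega = (1-q) \delta_0 + q B$ on $\ZZ$ is symmetric
and has variance $1$. By Jensen's inequality and the convexity of $G$,
\[ \log \sum_l \omega(l) \phi(k+l) \geq \sum_l \omega(l) \big[ G(k+l) - \alpha (k+l)^2 \big]
   \geq \log \phi(k) - \alpha~. \]
That is,
\begin{equation}\label{moveB}
\phi(1) \phi(k) \leq (1-q) \, \phi(k) + q \, u(k)~.
\end{equation}

The third inequality states that, for $r \geq C$,
\begin{equation}\label{moveC}
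\phi(1) \, u(r) \leq u \big( \sqrt{r^2+1} \big) + C r^{-11} \sum_{1 \leq k \leq 3r} \phi(k)~.
\end{equation}
It follows, on multiplying by $e^{\alpha r^2}$ and integrating from $r$ to
$\sqrt{r^2+1}$, from
\begin{equation}\label{diff}
- u'(r) \leq 2 \alpha r \, u(r) + C r^{-10} \sum_{1 \leq k \leq 2r} \phi(k)~,
\qquad r \geq C~.
\end{equation}
We prove (\ref{diff}) in two cases.

\vspace{1mm}\noindent{\em Case 1: $\alpha \leq r^{-3/2}$.} Put $F(x) = e^{-\alpha x^2}$ and
\[ L(r) = \sum_k B(k-r) F(k)~, \qquad \bar L(r) = \int B(x-r) F(x) \, dx~. \]
The ratio $u(r)/L(r)$ is the mean of $e^G$ with respect to weights proportional to
$B(k-r)F(k)$. As $B$ is log-concave, these distributions have monotone likelihood ratio
in $r$. They are supported where $G$ is non-decreasing. Hence $u/L$ is non-decreasing, and
$u'/u \geq L'/L$. Next,
\[ \bar L(r) = F(r) \int B(\xi) \, e^{-\alpha \xi^2} \cosh (2 \alpha r \xi) \, d\xi~, \]
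so $\bar L' \geq -2 \alpha r \bar L$ and $\bar L \geq c F(r)$.

The function $\xi \mapsto F(r+\xi)/F(r)$ is bounded by an absolute constant in the complex
disc $|\xi| \leq \sqrt r$. On $|\xi| \leq J$ it therefore differs from its Taylor
polynomial of degree $J-1$ by at most $C r^{-J/2}$. By (\ref{repr}) and its derivative
in $r$,
\[ |L - \bar L| + |L' - \bar L'| \leq C r^{-J/2} F(r)~. \]
Thus $u'/u \geq -2\alpha r - C r^{-J/2}$, and (\ref{diff}) follows.

\vspace{1mm}\noindent{\em Case 2: $\alpha > r^{-3/2}$.} Since
$B'(x) = B_{J-1}(x + \frac12) - B_{J-1}(x - \frac12)$, summation by parts gives
\[ -u'(r) = \sum_k b_k \big( \phi(k) - \phi(k+1) \big)~, \qquad
   b_k = B_{J-1}(k - r + \tfrac12) \leq 1~. \]
Only the terms with $-J/2 < k-r < J/2 - 1$ are present. Put $\gamma = \alpha r^{7/8}$.
There are three kinds of terms.

Suppose first that $b_k > r^{1/8} B(k-r)$. For large $r$ this is possible only if
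$k - r = -J/2 + \xi$ with $0 < \xi < 1$. There $B(k-r) = \xi^{J-1}/(J-1)!$ and
$b_k = \xi^{J-2}/(J-2)!$. Hence $\xi < J r^{-1/8}$, and the term is at most
$C r^{-10} \phi(k)$.

Suppose next that $\phi(k+1) < e^{-\gamma} \phi(k)$. For $l \geq 1$, convexity gives
$G(k) - G(k-l) \leq l \, (G(k+1) - G(k))$, whence
\[ \log \phi(k) - \log \phi(k-l) \leq - \gamma l + \alpha l (l+1)~. \]
For $l = \lfloor r^{7/8}/2 \rfloor$ the right-hand side is at most
$-c \alpha r^{7/4} \leq -c r^{1/4}$. So the term is at most $C r^{-10} \phi(k-l)$, and
$k - l \geq 1$.

Every other term is at most $r^{1/8} B(k-r) \cdot \gamma \phi(k) = \alpha r B(k-r)\phi(k)$.
Adding up, we obtain (\ref{diff}).

\step{4:} Now we merge the entries of a row. Let $\psi(k,j)$ be the value of $\Psi_t$ at
a vector with first coordinate $k$, with $j$ other coordinates equal to $1$, and with the
rest zero. Let $U(r,j) = \sum_k B(k-r) \psi(k,j)$. For $0 \leq j \leq n-2$, apply Step~2
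with $j$ ones among $x_3, \dots, x_n$. It gives
\[ \psi(k,j) = \EE \big[ \Theta(0,0) \phi(k) \big]~, \qquad
   \psi(k,j+1) \leq \EE \big[ \Theta(0,0) \phi(1) \phi(k) \big]~, \]
with the same random $\Theta$ for all $k$. In particular
$\psi(k,j) \leq \psi(k,0) = f_{n-1}(kt)$. Inequalities (\ref{moveA}), (\ref{moveB}) and
(\ref{moveC}) become
\begin{align}
\psi(k,j+1) &\leq \tfrac{2k}{2k+1} \, \psi(k,j) + \tfrac{1}{2k+1} \, \psi(k+1,j)~, \label{A} \\
\psi(k,j+1) &\leq (1-q) \, \psi(k,j) + q \, U(k,j)~, \label{B} \\
U(r,j+1) &\leq U \big( \sqrt{r^2+1}, j \big)
   + C r^{-11} \sum_{1 \leq k \leq 3r} f_{n-1}(kt)~. \label{C}
\end{align}

We claim that for $1 \leq N \leq n$ there are finitely many weights $W_N(k) \geq 0$,
$k \geq 1$, not depending on $t$, such that
\begin{equation}\label{merge}
\psi(1, N-1) \leq \sum_{k \geq 1} W_N(k) f_{n-1}(kt)~,
\end{equation}
\begin{equation}\label{weights}
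\sum_k W_N(k) \leq 1 + \frac{C}{N}~, \qquad
\sum_k W_N(k) \left( \frac{N}{k^2} \right)^{1/4} \leq 1 + \frac{C}{N}~.
\end{equation}
For bounded $N$ we may take $W_N = \delta_1$. Let $N$ be large and
$r_0 = \lceil N^{1/3} \rceil$. Read (\ref{A})--(\ref{C}) as the transitions of a Markov
chain which starts from $\psi(1,N-1)$ and makes $N-1$ steps. Use (\ref{A}) until $k$
reaches $r_0$, then (\ref{B}) until $\psi$ turns into $U$, and then (\ref{C}). The error
terms in (\ref{C}) have total weight at most $C N r_0^{-10} \leq C N^{-2}$, which is
negligible in (\ref{weights}).

The rest of $W_N$ is the law of a random integer $K \geq 1$, described as follows. The
duration $\tau$ of the first two stages, if they are run to completion, is a sum of
independent geometric variables with means $3, 5, \dots, 2r_0 - 1$ and $1/q$. Hence
\[ \EE \tau = r_0^2 - 1 + 1/q~, \qquad \operatorname{Var} \tau \leq C r_0^3 \leq CN~, \]
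and the bound $\EE \exp(c\tau/r_0) \leq \exp(C r_0)$ gives
$\PP\{\tau > N/4\} \leq C N^{-10}$. If $\tau \geq N$, then $1 \leq K \leq r_0$. Otherwise
$K$ has the conditional law $B(\cdot - R)$, where
\[ R^2 = r_0^2 + N - 1 - \tau = N + (\EE \tau - \tau) - 1/q~. \]
This law has mean $R$ and is supported within distance $J/2$ of $R$. Therefore
\begin{equation}\label{moments}
\EE K^2 \geq N - C~, \quad \EE (K^2 - N)^2 \leq CN~, \quad
\PP \{ K^2 < N/2 \} \leq C N^{-2}~.
\end{equation}
For $v \geq 1/N$ we have
\begin{equation}\label{taylor}
v^{-1/4} \leq 1 - \tfrac14 (v-1) + (v-1)^2 + N^{1/4} \, \mathbf{1}_{\{v < 1/2\}}~.
\end{equation}
Taking $v = K^2/N$ and using (\ref{moments}), we obtain (\ref{weights}).

\step{5:} With $v = 1 - \cos u$, and since $\lambda \leq 1$,
\[ e^{-\lambda v} \leq 1 - \lambda v + \lambda v^2/2
   = 1 - \frac{\lambda}{4} (1 - \cos 2u)~. \]
The right-hand side is the characteristic function of a variable that takes each of the
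values $\pm 2$ with probability $\lambda/8$ and vanishes otherwise. As in Step~1,
replacing the first row of $Y_n$ by such variables can only increase $f_n(t)$. The number
$N$ of non-zero entries of the new row is binomial with parameters $n$ and $\lambda/4$.
Apply (\ref{merge}) with $2t$ in place of $t$, and average over $t = Tg$:
\begin{equation}\label{rec}
Q_n(T) \leq e^{-\lambda n/4}
   + \EE \Big[ \mathbf{1}_{\{N \geq 1\}} \sum_k W_N(k) \, Q_{n-1}(2kT) \Big]~.
\end{equation}
By the argument in (\ref{taylor}), applied to the binomial distribution,
\[ \EE \, \mathbf{1}_{\{N \geq 1\}} \Big( 1 + \frac CN \Big) \leq 1 + \frac{C}{n}~, \qquad
   \EE \, \mathbf{1}_{\{N \geq 1\}} \Big( \frac{\lambda n}{4N} \Big)^{1/4}
      \Big( 1 + \frac CN \Big) \leq 1 + \frac{C}{n}~. \]
Consider the statement
\begin{equation}\label{ab}
Q_n(T) \leq a_n \, (T^2 \lambda^n n!)^{-1/4} + b_n \quad \text{for all } T > 0~.
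\end{equation}
By (\ref{weights}) and (\ref{rec}), if it holds for $n-1$, then it holds for $n$ with
\[ a_n = (1 + C/n) \, a_{n-1}~, \qquad b_n = (1 + C/n) \, b_{n-1} + e^{-\lambda n/4}~. \]

Let $\mathcal E$ be an independent standard exponential variable. Then
$Q_m(T) = \PP \{ T^2 (\per Y_m)^2 \leq 2 \mathcal E \}$. So by Proposition~\ref{prop},
(\ref{ab}) holds for every index $m \geq 1$ with $a_m = C_1^m$ and $b_m = C e^{-cm}$, for some
constant $C_1 \geq 2$. Iterate from $m$ to $n$, and use (\ref{smooth}) with
$r = \eps \sqrt{n!}$. Then $T^2 \lambda^n n! = \eps^{-2}$, and we get
\[ \LL \left( \per A; \, \eps \sqrt{n!} \right)
   \leq C n^C \left\{ C_1^m \sqrt{\eps} + e^{-cm} \right\}~, \qquad 1 \leq m \leq n~. \]
For $0 < \eps < 1$, the choice
\[ m = \min \left( n, \, \left\lceil \frac{\log (1/\eps)}{4 \log C_1} \right\rceil \right) \]
yields (\ref{main}). The case $\eps \geq 1$ is trivial, and the case $\eps = 0$ follows by
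monotonicity.

\section{Proof of Proposition~\ref{prop}}\label{crude}

\step{1:} We need a comparison between a random sum of vectors and a thinned version of it,
with constants independent of the dimension. Comparisons of this kind go back to Kesten
\cite{K}, Hal\'asz \cite{H}, and Kahn, Koml\'os and Szemer\'edi \cite{KKS}.

Let $v_j$ be finitely many vectors in a Euclidean space. Put
$D = \sum_j \min(1, |v_j|^2)$, and let $X_\rho = \sum_j x_j v_j$, where the $x_j$ are
independent and have rate $\rho$. We claim that there is an absolute constant $C_0$ such
that, for every integer $k \geq 1$ and $\mu = 1/(16k^3)$,
\begin{equation}\label{thin}
\PP \{ |X_\rho| \leq 1 \} \leq \frac{C_0}{k} \, \EE \exp \{ - |X_{\mu\rho}|^2/2 \}
\qquad \text{whenever } \rho D \geq C_0 k^3~.
\end{equation}
In particular,
\begin{equation}\label{abs}
\PP \{ |X_\rho| \leq 1 \} \leq C (\rho D)^{-1/3}~.
\end{equation}

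The characteristic function of $X_{\mu\rho}$ is $e^{-\mu H}$, where
\[ H(\theta) = \rho \sum_j (1 - \cos \ip{\theta}{v_j})
   = \frac{\rho}{2} \sum_j \big| 1 - e^{i \ip{\theta}{v_j}} \big|^2~. \]
The function $\sqrt H$ is even, continuous and subadditive. Fix $\eta$ with
$H(\eta) \geq 9k^3$, and choose $t_1, \dots, t_k \in [0,1]$ with $H(t_l \eta) = 9 l^2 k$.
The $k$ translates of $E = \{H \leq k\}$ by the vectors $t_l \eta$ are disjoint, and they
lie in $\{\mu H \leq 1\}$.

Let $\nu$ and $\nu'$ be the laws of $\Gamma + g\eta$ and $\Gamma + \sqrt2 g \eta$, where
$\Gamma$ is a standard Gaussian vector independent of $g$. For $|t| \leq 1$, the translate
of $\nu$ by $t\eta$ is at most $3\nu'$. Hence
$k \nu(E) \leq 3e \int e^{-\mu H} d\nu'$. Outside $E$ we have
$e^{-H} \leq e^{-k/2} e^{-\mu H}$. Thus
$\int e^{-H} d\nu \leq (12/k) \int e^{-\mu H} d\nu'$, which implies
\begin{equation}\label{eta}
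\EE \exp \left\{ - |X_\rho|^2/2 - \ip{\eta}{X_\rho}^2/2 \right\}
   \leq \frac{12}{k} \, \EE \exp \{ - |X_{\mu\rho}|^2/2 \}~.
\end{equation}

Now let $\eta$ be a standard Gaussian vector. Then $\EE H(\eta) \geq \rho D/3$, and
$(\EE H(\eta)^2)^{1/2} \leq 2 \rho D$ by Minkowski's inequality. If $\rho D \geq 54 k^3$,
the Paley--Zygmund inequality gives $\PP\{H(\eta) \geq 9k^3\} \geq 1/144$. For each fixed
$x$ with $|x| \leq 1$, we also have $\PP\{|\ip{\eta}{x}| > 17\} \leq 1/289$. Integrating
(\ref{eta}) over $\{H(\eta) \geq 9k^3\}$ therefore proves (\ref{thin}).

\step{2:} Let $Y$ be a matrix with $m$ rows and $d \geq m$ columns, and call $s = d - m$
its {\em excess}. For a set $I$ of $m$ columns, let $Y_I$ be the corresponding square
submatrix. Define
\[ Z(Y) = \frac{1}{m!} \binom{d}{m}^{-1} \sum_{|I| = m} (\per Y_I)^2~, \]
with $Z = 1$ if $m = 0$. Let $x$ be the last row of $Y$, let $Y'$ consist of the other
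rows, and let $Y'_j$ be $Y'$ without its $j$-th column. Expanding along $x$, we have
\[ Z(Y) = \Big| \sum_j x_j v_j \Big|^2~, \qquad
   v_j(I) = \mathbf{1}_{\{j \in I\}} \per Y'_{I \setminus \{j\}}~, \]
where the Euclidean norm is normalised as in the definition of $Z$. Counting subsets shows
that
\begin{equation}\label{vj}
|v_j|^2 = \frac{Z(Y'_j)}{d}~, \qquad \sum_j |v_j|^2 = Z(Y')~, \qquad
|v_j|^2 \leq \frac{Z(Y')}{s+1}~.
\end{equation}
Consequently, for $\eps > 0$,
\begin{equation}\label{Deps}
D_\eps := \sum_j \min \left( 1, \frac{|v_j|^2}{\eps^2} \right)
   \geq \min \left( s+1, \frac{Z(Y')}{\eps^2} \right)~.
\end{equation}

We now fix the constants. Let $1-p$ be the largest atom of a variable of rate $\lambda$.
Choose $k$ so that $\delta = C_0/k \leq p/32$, and put
\[ \mu = \frac{1}{16k^3}~, \qquad D_0 = \frac{C_0 k^3}{\lambda}~, \qquad
   \Lambda = \frac{4D_0}{p}~. \]
Let $1 - p'$ be the largest atom of a variable of rate $\mu\lambda$. Finally let
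$s_* = \lceil \kappa n \rceil$, where $\kappa > 0$ is a small constant chosen in Step~4. We
may assume that $n$ is large.

All the matrices below have independent entries. Each row is either {\em full} (all its
entries have rate $\lambda$) or {\em thin} (all its entries have rate $\mu\lambda$). Such a
matrix $Y$ is said to have {\em type $(a,b)$} if
\[ \PP \{ Z(Y) \leq \eps^2 \} \leq a \sqrt\eps + b \quad \text{for all } \eps > 0~. \]
In that case $\EE \exp\{-Z(Y)/2\eps^2\} \leq C a \sqrt\eps + b$. Our goal is to show that
$Y_n$ has type $(C^n, e^{-cn})$.

\step{3:} Suppose that $Y$ has excess $s_*$, between $3n/4$ and $n$ columns, and at most
$n/4$ thin rows. We show that it has type $(C^n, b_*)$, where
\begin{equation}\label{bstar}
b_* = 2n \left( e^{-p'n/16} + e^{-p s_*/8} \right)~.
\end{equation}
As in \cite{TV,C}, we expose the rows one by one. Take the thin rows first, and let $Z_l$
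be the value of $Z$ on the first $l$ rows. The excess $s = d - l$ is at least $n/2$ when
the $l$-th row is thin, and at least $s_*$ in any case. Condition on the first $l-1$ rows,
and assume $Z_{l-1} > 0$. By (\ref{abs}) and (\ref{Deps}),
\begin{equation}\label{ratio}
\PP \{ Z_l \leq t Z_{l-1} \} \leq C \big( t^{1/3} + n^{-1/3} \big)~, \qquad t > 0~.
\end{equation}

We also need an exponential bound. Let $x$ be the $l$-th row, and let $\bar p$ be $p$ or
$p'$ according as $x$ is full or thin. For a set $I$ of $l-1$ columns, let $P_I$ be the
permanent on these columns and the first $l-1$ rows. Given $(x_i)_{i \in I}$, the $s+1$
permanents of order $l$ on the column sets $I \cup \{j\}$, $j \notin I$, have the form
$x_j P_I + \text{const}_j$. They are independent, and each has modulus at least $|P_I|/2$
with probability at least $\bar p$. Call $I$ bad if this happens for fewer than
$\bar p (s+1)/2$ of them. By Chernoff's bound, $I$ is bad with probability at most
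$e^{-\bar p (s+1)/8}$.

By Markov's inequality, outside an event of probability $2 e^{-\bar p (s+1)/8}$ the bad
sets carry at most half of $\sum_I P_I^2$. Averaging over the pairs $(I,j)$ then gives
$Z_l \geq \bar p Z_{l-1} / (16 l)$.

Thus the event $\mathcal G$ that $Z_l \geq (c/n) Z_{l-1}$ for all $l$ has probability at
least $1 - b_*$. By (\ref{ratio}), and since $1/4 < 1/3$, the conditional expectation of
$(Z_l/Z_{l-1})^{-1/4} \, \mathbf{1}_{\{Z_l \geq (c/n) Z_{l-1}\}}$ is at most $C$. Hence
$\EE [ Z(Y)^{-1/4} \mathbf{1}_{\mathcal G} ] \leq C^n$, and the claim follows from Markov's
inequality.

\step{4} (compare \cite{HKS}): Let $Y$ have $d \geq \Lambda$ columns and excess $s$, and
suppose its last row is full. Let $Y^\circ$ be obtained by replacing this row with a thin
one. We claim that
\begin{equation}\label{three}\begin{split}
\PP \{ Z(Y) \leq \eps^2 \} \leq{}& \delta \, \EE \exp \{ - Z(Y^\circ)/2\eps^2 \}
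   + \PP \{ Z(Y') \leq \Lambda \eps^2 \} \\
 &+ \mathbf{1}_{\{s + 1 < D_0\}} \left( 1 - \tfrac{3p}{4} \right)
   \PP \{ Z(Y'_1) \leq \Lambda \eps^2 \}~.
\end{split}\end{equation}
Condition on $Y'$. If $D_\eps \geq D_0$, then (\ref{thin}) for the vectors $v_j/\eps$ gives
the first term. The event $Z(Y') \leq \Lambda\eps^2$ gives the second term.

It remains to consider the case $D_\eps < D_0$ and $Z(Y') > \Lambda \eps^2$. Here
$s + 1 < D_0$ by (\ref{Deps}). Some $|v_j|$ exceeds $2\eps$, since otherwise
$Z(Y') \leq 4 D_\eps \eps^2 < \Lambda\eps^2$. Given the other entries, at most one value of
$x_j$ is then compatible with $Z(Y) \leq \eps^2$. So this event has conditional probability
at most $1-p$. Moreover, by (\ref{vj}), every $j$ with $Z(Y'_j) > \Lambda\eps^2$ contributes
at least $\Lambda/d$ to $D_\eps$. The proportion of such $j$ is therefore at most
$D_0/\Lambda = p/4$. As the columns are exchangeable, the present case has probability at
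most
\[ (1 - p/4)^{-1} \, \PP \{ Z(Y'_1) \leq \Lambda\eps^2 \}~. \]
Since $(1-p)/(1-p/4) \leq 1 - 3p/4$, this proves (\ref{three}).

It follows that if $Y^\circ$, $Y'$ and $Y'_1$ have types $(a, b^\circ)$, $(a, b')$ and
$(a, b'')$, then $Y$ has type
\[ \Big( Ca, \;\; \delta b^\circ + b'
   + \mathbf{1}_{\{s+1 < D_0\}} \big( 1 - \tfrac{3p}{4} \big) b'' \Big)~. \]
The passage to $Y'$ raises the excess by one and has weight $1$. The other two passages keep
the excess. Their total weight is at most $1 - p/2$, and it equals $\delta$ when
$s + 1 \geq D_0$.

Start from $Y_n$ and iterate, each time moving a full row to the last position. Stop when
the excess reaches $s_*$, where Step~3 applies, or else after $n_1 = \lfloor n/4 \rfloor$
steps, where we use the trivial type $(0,1)$. Summing the weights of all the paths, we find
that $Y_n$ has type $(C^n, b)$ with
\[ b = \sum_{s < s_*} \binom{n_1}{s} \left( 1 - \frac p2 \right)^{n_1 - s}
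   + \left( \frac 2p \right)^{D_0} (1-\delta)^{-s_*} \, b_*~. \]
If $\kappa$ is small enough, the first sum is at most $e^{-cn}$, and
$p s_*/16 \leq p'n/32$. Since $(1-\delta)^{-s_*} \leq e^{p s_*/16}$, the second term is also
at most $e^{-cn}$, by (\ref{bstar}). The proposition is proved.

\section{Remarks}

\begin{enumerate}
\item Let $X$ have variance one, finite fourth moment and characteristic function $\chi$.
Suppose that $X$ is a lattice variable, or that it satisfies Cram\'er's condition
$\limsup_{u \to \infty} |\chi(u)| < 1$. Then (\ref{hyp}) holds for some $h$.

Indeed, let $X'$ be an independent copy of $X$, and put $m_4 = \EE (X - X')^4$ and
$V = (1 - |\chi|^2)/2$. Then $|\chi| \leq e^{-V}$ and
$V(u) \geq u^2/2 - m_4 u^4/48$. If $h^2 \geq m_4$ and $|u| \leq \pi/h$, then
\[ (1 - \cos hu)/h^2 \leq u^2/2 - h^2 u^4/48 \leq V(u)~. \]
For $\pi/h \leq |u| \leq m_4^{-1/2}$ we have $V(u) \geq u^2/4 \geq 2/h^2$. Under Cram\'er's
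condition, $V$ is bounded away from zero for the remaining $u$, so every large $h$ will do.
In the lattice case, take for $h$ a large multiple of the maximal span and use periodicity.

\item Condition (\ref{hyp}) is unaffected by shifts. Hence (\ref{main}) also holds for
$\per(A + A_0)$, with the same constants, for every deterministic real matrix $A_0$. In
Theorem~\ref{thm2} the term $e^{-cn}$ cannot be removed, because a row may vanish with
exponentially small probability.

\item If only (\ref{A}) were used in the merging, $K^2$ would have variance of order
$N^{3/2}$. The error $C/N$ in (\ref{weights}) would become $C/\sqrt N$, and the factor $n^C$
in (\ref{main}) would become $\exp(C\sqrt n)$. The splines reduce the variance to $O(N)$.

\item Three questions remain open here. We expect that $\eps^c$ can be replaced by $\eps$,
but the proof does not give this. Laws that are neither lattice nor of Cram\'er type, such
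as one supported on three incommensurable points, are not covered by Remark~1. Finally, Vu's conjecture
(see \cite{V}) that the permanent of a random sign matrix vanishes with super-exponentially
small probability is beyond this method, since the comparison matrix $Y_n$ can have zero
rows.
\end{enumerate}

\end{document}
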